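# The φ⁴₃ Hamiltonian and two-particle asymptotic completeness in the full high temperature phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-particle asymptotic completeness for the φ⁴ quantum field theory in three space-time dimensions, for every coupling constant and every bare mass above the critical one.

**Contents**

1. Introduction
2. The φ⁴₃ Hamiltonian at bounded energy
3. Particles and scattering

A. Appendix

## 1 Introduction

This paper has two aims. The first is to describe the states of bounded energy of the Hamiltonian

$$
H=\int_{\mathbb R^2}\Big(\tfrac12\pi^2+\tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac{\sigma-\infty}{2}\phi^2\Big)d\mathbf x-\infty \tag{1.1}
$$

for arbitrary $\lambda>0$ and every $\sigma$ above the critical value. The second is to prove two-particle asymptotic completeness,

$$
1_{[0,3m)}(M)\,\mathcal H=\mathbb C\Omega\oplus 1_{[0,3m)}(M)\big(\mathcal H_1\oplus\mathcal H_2^{\rm out}\big). \tag{1.2}
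$$

Here $M$ is the mass operator, $m$ the mass gap, $\mathcal H_1$ the space of one-particle states and $\mathcal H_2^{\rm out}$ the space of outgoing Haag–Ruelle pairs. For states that are even under $\phi\to-\phi$ we reach $4m$. Both thresholds are optimal, since states of three and four particles begin there.

The infinities in (1.1) stand for the mass and vacuum energy renormalizations. We define $H$ by Osterwalder–Schrader reconstruction from the continuum limit of lattice measures.

Informally, (1.2) holds because a state of energy below $3m$ consists of at most two localized excitations, which eventually separate. This picture goes back to Haag and Swieca [HS]. It does not follow from the axioms: the even part of a free field has pairs of particles but no one-particle states.

The φ⁴₃ model has been constructed by several methods, including cluster expansions [FO, MS], lattice approximation and correlation inequalities [Pa, BFS], and stochastic quantization [GH, DHYZ]. Results valid up to the critical point include the log-Sobolev inequality [BD] and ergodicity of the stochastic dynamics [Erg].

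On the side of particle structure, isolated mass shells are known at weak coupling in two [GJS] and three [Bu] dimensions. For weakly coupled $P(\phi)_2$ models, two-body completeness was proved by Spencer and Zirilli [SZ] and three-body completeness by Combescure and Dunlop [CD]. Lechner [Le] constructed complete two-dimensional models with factorizing S-matrices. Other non-perturbative results include the absence of even bound states [Fe, Sp], Ornstein–Zernike theory for lattice Ising models [CIV], and a particle pole for the two-dimensional $O(3)$ field [OA]. Dybalski and Gérard [DG] proved that two-particle detectors converge in general massive theories, which does not by itself give completeness. To our knowledge, (1.2) has not been established for φ⁴₃ outside weak coupling.

The main difficulty is that the Bethe–Salpeter analysis of [SZ] rests on a convergent expansion, and none is available at strong coupling. In Section 2 we prove instead that finitely many truncated correlations detect every state of bounded energy, with a uniform constant. We observe the Euclidean field through Gaussian noise, as in stochastic localization [El, CE]. The method of Bauerschmidt and Dagallier [BD], based on the inequality of Ding, Song and Sun [DSS], shows that a sufficiently precise observation retains a fixed fraction of such a state. A version of Poon's parabolic frequency [Po] then bounds the order at which this fraction vanishes as the precision tends to zero. Related arguments give polynomial approximation under log-concave measures ([BK], [Sc, Appendix H]); see also [CGMV] for spin systems.

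In Section 3 we pass to real time. Locality and the mass gap reduce all these correlations to those with one or two operators. The remaining two-body wave function solves an inhomogeneous equation of the type derived in [DG], and we treat it by the method of Enss [En]. We do not address completeness at higher energies, nor do we exclude further particles of mass greater than $m$.

**Notation.** Points are $x=(x_0,\mathbf x)\in\mathbb R\times\mathbb R^2$, and $\theta$ is the reflection $x_0\to-x_0$. On $\varepsilon\mathbb Z^3$, with $\varepsilon=2^{-k}$ small, $\int$ means $\varepsilon^3\sum$. Norms and gradients in field space refer to the corresponding $L^2$ structure. On a time slice we use $\varepsilon^2\sum$ and write $\nabla_{\rm sl}$. Constants never depend on $\varepsilon$ or on the volume. Inner products are antilinear in the first argument. The facts (C1)–(C5) and (W1)–(W4) are listed in the Appendix.

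## 2 The φ⁴₃ Hamiltonian at bounded energy

We first define the model and state the result of this section.

**Definition 2.1.** Let $C_s=(1+s-\Delta^\varepsilon)^{-1}$ and $a_\varepsilon=-3\lambda C_0(0)+6\lambda^2\int C_0^3$. For finite $\Lambda\subset\varepsilon\mathbb Z^3$ set

$$
\nu_\Lambda(d\phi)\propto\exp\Big(-\int\tfrac12|\nabla^\varepsilon\phi|^2+\tfrac\lambda4\phi^4+\tfrac{\sigma+a_\varepsilon}2\phi^2\Big)d\phi,\qquad \phi=0\text{ off }\Lambda .
$$

A *tilt* is a probability measure proportional to $e^{\langle h,\phi\rangle-\frac12\int w\phi^2}\nu_\Lambda$, with $h$ real and $w\ge0$.

As in [BD], let $\sigma_c(\lambda)\in\mathbb R$ be the infimum of those $\sigma$ for which the periodic susceptibility is bounded uniformly in the spacing and the period. **Throughout, $\lambda>0$ and $\sigma>\sigma_c(\lambda)$.**

**Theorem 2.2** ([Pa]). *Let $\Lambda_R=(-R/2,R/2)^3$. The moments of $\nu_{\Lambda_R}$ converge as $\varepsilon\to0$ and then $R\to\infty$. The limits are the Schwinger functions of a theory satisfying the Wightman axioms, except possibly uniqueness of the vacuum.*

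We use this theorem only for the existence and Euclidean invariance of the limit. Our proofs apply equally to any rotation invariant subsequential limit.

For a polynomial $Q$ in fields at positive times, let $\widehat Q\in\mathcal H$ be its Osterwalder–Schrader vector, so that $\|\widehat Q\|^2=\mathbb E[\overline{\theta Q}\,Q]$. Wick products always refer to the interacting measure under consideration:

$$
\frac{e^{\phi(v)}}{\mathbb E e^{\phi(v)}}=\sum_{n\ge0}\frac1{n!}:\!\phi^n\!:(v^{\otimes n}).
$$

Let $D=(0,3)\times\mathbb R^2$, and let $V_ng$ be the vector associated with $:\!\phi^n\!:(g)$. An *ordered product* is a function $g=g_1\otimes\dots\otimes g_n$ whose factors $g_j\in C_c^\infty(D)$ have disjoint, increasing time supports. For $\mathbf a\in(\mathbb Z^2)^n$, we obtain $g_{\mathbf a}$ by translating $g_j$ by $\mathbf a_j$.

**Theorem 2.3.** *The vacuum is unique and $m=\inf\operatorname{spec}H|_{\Omega^\perp}>0$. For every $E<\infty$ there are a finite set $\mathcal G$ of ordered products and $C<\infty$ such that*

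$$
\|\Psi\|^2\le C\sum_{g\in\mathcal G}\ \sum_{\mathbf a\in(\mathbb Z^2)^{n(g)}}|\langle V_{n(g)}\,g_{\mathbf a},\Psi\rangle|^2,\qquad \Psi\in1_{(0,E]}(H)\mathcal H . \tag{2.1}
$$

Subsections 2.1 and 2.2 contain inequalities for the lattice measures. In Subsection 2.3 we apply them to the transfer operator, and in Subsection 2.4 we remove the cutoffs.

### 2.1 Stochastic localization and functional inequalities

Let $G_s$ be the infinite volume lattice two-point function with $\sigma+s$ in place of $\sigma$, and put $G=G_0$. By (C1) and (C2), every tilt with $w\ge s$ satisfies

$$
0\le\operatorname{Cov}(\phi_x,\phi_y)\le G_s(x-y). \tag{2.2}
$$

By (C5), there are $\chi<\infty$ and $r\in L^1(0,\infty)$ with

$$
\int G_s\le\chi,\qquad \int(G_s-C_s)_+\le r(s). \tag{2.3}
$$

Let $\phi$ be distributed according to a tilt and let $U\subset\Lambda$. The *observation on $U$* is $Y_s=s\phi|_U+\beta_s$, where $\beta$ is an independent standard Brownian motion in $L^2(U)$. Given the observation up to time $s$, with $Y_s=h$, the law of $\phi$ acquires the factor $e^{\langle h,\phi\rangle-\frac s2\int_U\phi^2}$. It is therefore again a tilt.

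Write $F_s(h)$ for the mean of a function $F$ in this law. Write $\bar\phi_s(h)$ for the mean of $\phi|_U$, and $\Gamma_s=\nabla\bar\phi_s$ for its covariance. The process $Y$ is a diffusion with drift $\bar\phi_s$, and direct differentiation gives

$$
\partial_sF_s+\tfrac12\Delta F_s+\langle\bar\phi_s,\nabla F_s\rangle=0 .
$$

Set $\alpha_n(s)=\mathbb E\|\nabla^nF_s(Y_s)\|^2$, with the norm of $L^2(U^n)$. Differentiating the equation $n$ times and using Itô's formula, we get

$$
\alpha_n'=\alpha_{n+1}-2\,\mathbb E\Big\langle\nabla^nF_s,\sum_{\emptyset\ne I\subset\{1,\dots,n\}}\int_U\nabla^I\bar\phi_s(z)\,\nabla^{I^c}\nabla_zF_s\,dz\Big\rangle . \tag{2.4}
$$

In particular $\alpha_0'=\alpha_1$ and $\alpha_1'=\alpha_2-2\mathbb E\langle\nabla F_s,\Gamma_s\nabla F_s\rangle$.

Part (a) of the next lemma is the Poincaré form of the argument in [BD].

**Lemma 2.4.**

(a) *Every tilt satisfies $\operatorname{Var}F\le C\,\mathbb E\|\nabla F\|^2$, with the same $C$.*

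(b) *For every $\delta>0$ there is $\kappa<\infty$ with the following property. If $F$ depends only on fields at times in $[1,2]$, and $Y$ is the observation on $\Lambda\cap D$, then*
$$\mathbb E\operatorname{Var}(F\mid Y_\kappa)\le\delta^2\,\mathbb E\|\nabla F\|^2 .$$

*Proof.* By approximation, assume that $F$ and $\nabla F$ are bounded. Start with the observation $Y^\Lambda$ on all of $\Lambda$. For $K\ge0$ let

$$
\rho(x)=1+K\min\{1,\operatorname{dist}(x_0,[1,2])\},\qquad \alpha^\rho(s)=\mathbb E\|\rho\nabla F_s\|^2 .
$$

We have $\rho(x)/\rho(y)\le1+K\min\{1,|x-y|\}$ and $\int|x|C_s(x)\lesssim(1+s)^{-3/2}$. Thus (2.2), (2.3) and Schur's test give

$$
\|\rho\Gamma_s\rho^{-1}\|\le(1+s)^{-1}+(1+K)\tilde r(s),\qquad \tilde r(s)=r(s)+C(1+s)^{-3/2}.
$$

As in (2.4), $(\alpha^\rho)'$ is at least $-2\alpha^\rho$ times this bound.

Let $\mathcal S$ be the action of the tilt. Integration by parts in the conditional law gives

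$$
T\nabla F_T(Y^\Lambda_T)=\mathbb E[\nabla F\mid Y_T^\Lambda]-\operatorname{Cov}(F,\nabla\mathcal S\mid Y_T^\Lambda).
$$

The last term tends to zero in $L^2$ as $T\to\infty$, because the observation determines $\phi$ in the limit. Hence $\limsup T^2\alpha^\rho(T)\le\mathbb E\|\rho\nabla F\|^2$. Integrating backwards from $T=\infty$,

$$
\alpha^\rho(s)\le(1+s)^{-2}\exp\Big(2(1+K)\int_s^\infty\tilde r\Big)\,\mathbb E\|\rho\nabla F\|^2 . \tag{2.5}
$$

With $K=0$ this proves (a), since $\operatorname{Var}F=\int_0^\infty\alpha_1$.

In (b) we have $\rho\nabla F=\nabla F$. Choose $\kappa\ge1$ with $(1+K)\int_\kappa^\infty\tilde r\le1$. Since $\rho=1+K$ off $D$, (2.5) yields

$$
\mathbb E\operatorname{Var}(F\mid Y^\Lambda_\kappa)\lesssim\kappa^{-1}\mathbb E\|\nabla F\|^2,\qquad
\mathbb E\int_{\Lambda\setminus D}|\nabla F_\kappa|^2\lesssim(K\kappa)^{-2}\,\mathbb E\|\nabla F\|^2 .
$$

Condition on $Y_\kappa=Y^\Lambda_\kappa|_D$. The law of $\phi$ is then a tilt. By (a) and the Gaussian Poincaré inequality, $\kappa\phi+\beta_\kappa$ on $\Lambda\setminus D$ has Poincaré constant at most $C\kappa^2+\kappa$. Applying this to $F_\kappa$ gives

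$$
\mathbb E\operatorname{Var}(F\mid Y_\kappa)\lesssim(\kappa^{-1}+K^{-2})\,\mathbb E\|\nabla F\|^2 .
$$

Take $K$ large, and then $\kappa$ large. ∎

**Lemma 2.5.** *For $n\ge1$ and all $s,h$, we have $\|\nabla^nF_s(h)\|^2\le c_n\operatorname{Var}(F\mid Y_s=h)$.*

*Proof.* In the conditional law, $\langle g,\nabla^nF_s(h)\rangle=\operatorname{Cov}(F,:\!\phi^n\!:(g))$. For symmetric $g$, the Wick product is centered and its gradient at $z$ is $n:\!\phi^{n-1}\!:(g(z,\cdot))$. Lemma 2.4(a) and induction give $\mathbb E|:\!\phi^n\!:(g)|^2\le C^n(n!)^2\|g\|^2$. Now use Cauchy–Schwarz. ∎

### 2.2 Monotonicity of the frequency

Put $u_nF(z_1,\dots,z_n)=\mathbb E[F:\!\phi(z_1)\cdots\phi(z_n)\!:]$, so that $\alpha_n(0)=\|u_nF\|^2_{L^2(U^n)}$.

**Proposition 2.6.** *For $\kappa\ge1$ and $\delta>0$ there are $N$ and $C$, independent of $U$, such that every $F\in L^2$ satisfies*

$$
\operatorname{Var}\mathbb E[F\mid Y_\kappa]\le\delta^2\operatorname{Var}F+C\sum_{n=1}^N\|u_nF\|^2 .
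$$

*Proof.* We may take $F$ bounded, centered and of variance one. By Lemma 2.5 all derivatives of $F_s$ are bounded, which justifies the integrations by parts below. Suppose that $\alpha_0(\kappa)>\delta^2$, since otherwise there is nothing to prove. Uniqueness of Laplace transforms shows that no $F_s$ is constant. Hence $\alpha_0,\alpha_1>0$ for $s>0$.

The law of $Y_s$ is $e^{-\mathcal U}dh$ with $\nabla^2\mathcal U=s^{-1}-\Gamma_s$, and $0\le\Gamma_s\le\chi$. Let $\mathcal L=\Delta-\langle\nabla\mathcal U,\nabla\rangle$. Bochner's identity and (2.4) give

$$
\mathbb E(\mathcal LF_s)^2=\alpha_2+\frac{\alpha_1}s-\mathbb E\langle\nabla F_s,\Gamma_s\nabla F_s\rangle\le\alpha_1'+\Big(\frac1s+\chi\Big)\alpha_1 .
$$

Since $\alpha_1=-\mathbb E[F_s\,\mathcal LF_s]$, we have $\alpha_1^2\le\alpha_0\,\mathbb E(\mathcal LF_s)^2$. The frequency $q=s\alpha_1/\alpha_0$ therefore satisfies

$$
(\log q)'=\frac1s+\frac{\alpha_1'}{\alpha_1}-\frac{\alpha_1}{\alpha_0}\ge-\chi .
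$$

Cauchy–Schwarz gives $\alpha_1\le\chi$, so $q\le N:=\lceil e^{\chi\kappa}\kappa\chi\delta^{-2}\rceil$ on $(0,\kappa]$. As $q=s(\log\alpha_0)'$,

$$
\alpha_0(s)\ge\delta^2(s/\kappa)^N,\qquad 0<s\le\kappa. \tag{2.6}
$$

For an upper bound, apply Lemma 2.5 to $\phi(v)$. This gives $\|\nabla^k\langle\bar\phi_s,v\rangle\|^2\le c_k\chi\|v\|^2$, and (2.4) implies

$$
\alpha_n'\le\alpha_{n+1}+C\sum_{j=1}^n\alpha_j\quad(1\le n\le N),\qquad \alpha_{N+1}\le c_{N+1}.
$$

Fix $s\le1$ and let $e(t)=\sum_{n=1}^Ns^n\alpha_n(t)$. Then $e'\le(s^{-1}+C)e+Cs^N$. Gronwall's lemma on $[0,s]$ gives

$$
\alpha_0(s)=\int_0^s\alpha_1\le\sup_{[0,s]}e\le C'\Big(\sum_{n=1}^N\alpha_n(0)+s^{N+1}\Big).
$$

Choose $s$ with $C's\le\delta^2\kappa^{-N}/2$. Comparison with (2.6) bounds $\sum_{n=1}^N\alpha_n(0)$ below by a positive constant. Since $\alpha_0(\kappa)\le1$, the claim follows. ∎

### 2.3 The transfer operator

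Consider the cylinder with cross-section $(-R/2,R/2)^2$, obtained by sending the time length of a box to infinity. By the Perron–Frobenius theorem, the marginals on finite sets converge in total variation and with all moments. The preceding inequalities therefore hold on the cylinder for local $F$ and observations on $D$.

The time slices $\phi_t$ form a reversible Markov chain. Its transition operator $\mathcal T$ is compact and satisfies $0\le\mathcal T\le1$. Let $\mathsf g(t)=\varepsilon^2\sum_{\mathbf x}G(t,\mathbf x)$. By (A.2), $\mathsf g(0)\lesssim1$.

**Lemma 2.7.** *Every square integrable function $\Psi$ of one slice satisfies*

$$
\mathbb E\|\nabla_{\rm sl}\mathcal T\Psi\|^2\le C\varepsilon^{-1}\langle\Psi,(1-\mathcal T^2)\Psi\rangle .
$$

*Proof.* The coupling between neighboring sites is $\varepsilon$, so $\nabla_{\rm sl}\mathcal T\Psi=\varepsilon^{-1}\operatorname{Cov}(\phi_\varepsilon,\Psi(\phi_\varepsilon)\mid\phi_0)$. Also $\mathbb E\operatorname{Var}(\Psi(\phi_\varepsilon)\mid\phi_0)=\langle\Psi,(1-\mathcal T^2)\Psi\rangle$. It suffices to show that the conditional covariance of $\phi_\varepsilon$ has operator norm $O(\varepsilon)$ on the slice. By (C2) and Schur's test, this follows from

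$$
\varepsilon^2\sum_{y:\,y_0=\varepsilon}G^+(x,y)\lesssim\varepsilon\qquad(x_0=\varepsilon), \tag{2.7}
$$

where $G^+$ is the two-point function of the half-cylinder $\{x_0>0\}$ with zero boundary condition.

Since $\sigma+a_\varepsilon\ge-C/\varepsilon$, we can choose $\tau\in\varepsilon\mathbb N$ with $\tau\asymp\sqrt\varepsilon$ and $\sigma+a_\varepsilon\ge-\tau^{-2}$. Let $G^\tau$ be the two-point function of the slab $0<x_0<\tau$ with zero boundary condition. The operator $-\Delta^\varepsilon-\tau^{-2}$ is positive there, and by (C1) its Green function dominates $G^\tau$. Summing over the spatial variable leaves a one-dimensional Green function, whence

$$
\varepsilon^2\sum_{\mathbf y}G^\tau\big((t,\mathbf x),(t',\mathbf y)\big)\lesssim t(\tau-t')/\tau,\qquad t\le t' . \tag{2.8}
$$

The same bound holds for the sum over $\mathbf x$.

In the half-cylinder let $b_x=\mathbb E[\phi_x\mid\phi_\tau]$. Then (C2) gives $G^+(x,y)\le G^\tau(x,y)+\operatorname{Cov}(b_x,b_y)$. By (2.8), the first term contributes $O(\varepsilon)$ to (2.7). For $z_0=\tau$, the ordinary partial derivatives satisfy

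$$
0\le\partial b_x/\partial\phi_z\le a(x,z):=\varepsilon\,G^\tau(x,z-\varepsilon e_0).
$$

The row and column sums of $a$ are $O(\varepsilon/\tau)$ by (2.8). By (C2),

$$
\operatorname{Cov}(b_x,b_y)\le\sum_{z,z'}a(x,z)\,a(y,z')\,G(z-z').
$$

The second term therefore contributes $O((\varepsilon/\tau)^2\,\mathsf g(0))=O(\varepsilon)$. ∎

**Corollary 2.8.** *There is $c>0$ such that $\mathcal T\le e^{-c\varepsilon}$ on centered functions, and*

$$
G(x)\lesssim(\varepsilon+|x|)^{-1}e^{-c|x|}. \tag{2.9}
$$

*Proof.* Let $\mathcal T\Psi=\xi\Psi$ with $0<\xi<1$ and $\|\Psi\|=1$. Apply Lemma 2.4(a) to $\sum_{j=1}^J\Psi(\phi_{j\varepsilon})$, divide by $J$ and let $J\to\infty$. With Lemma 2.7,

$$
\frac{1+\xi}{1-\xi}\lesssim\varepsilon^{-1}\mathbb E\|\nabla_{\rm sl}\Psi\|^2\lesssim\frac{1-\xi^2}{\varepsilon^2\xi^2}.
$$

Thus $1-\xi\gtrsim\varepsilon\xi$, which is the first claim. Applying it to linear functions and letting $R\to\infty$ gives $\mathsf g(t)\le e^{-ct}\mathsf g(0)$. Now (2.9) follows from (A.2) and (A.3), after decreasing $c$. ∎

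**Proposition 2.9.** *For every $\delta>0$ there are $N$ and $C$ such that each centered function $\Psi\in L^2$ of $\phi_0$ satisfies*

$$
\langle\Psi,\mathcal T^{3/\varepsilon}\Psi\rangle\le\delta\|\Psi\|^2+C\sum_{n=1}^N\|u_n\Psi\|^2_{L^2(D^n)} .
$$

*Proof.* We may take $\Psi$ real and bounded. Define

$$
F=\varepsilon\sum_{t\in\varepsilon\mathbb Z\cap[1,2)}(\mathcal T^{(3-t)/\varepsilon}\Psi)(\phi_t).
$$

Then $\mathbb E[F\mid\phi_0]=\mathcal T^{3/\varepsilon}\Psi$ and $\|F\|_{L^2}\le\|\Psi\|$. Since $\xi^{2k-2}(1-\xi^2)\le1/k$ on $[0,1]$, Lemma 2.7 gives $\mathbb E\|\nabla F\|^2\lesssim\|\Psi\|^2$. By Lemma 2.4(b),

$$
\langle\Psi,\mathcal T^{3/\varepsilon}\Psi\rangle=\mathbb E[\Psi F]\le\big\|\mathbb E[\Psi\mid Y_\kappa]\big\|_{L^2}\|\Psi\|+C\delta\|\Psi\|^2 .
$$

Apply Proposition 2.6 to $\Psi$, use Young's inequality and rename $\delta$. ∎

### 2.4 Removal of the cutoffs

*Proof of Theorem 2.3.* Let $Q$ be a real polynomial in fields smeared with compactly supported test functions at positive times. On the cylinder take $\Psi=\mathbb E[Q\mid\phi_0]-\mathbb EQ$. Writing $Q_t$ for the time translate of $Q$, the Markov property gives

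$$
\langle\Psi,\mathcal T^{t/\varepsilon}\Psi\rangle=\operatorname{Cov}(\theta Q,Q_t),\qquad u_n\Psi=u_n(\theta Q)\ \text{ on }D^n .
$$

Let $R\to\infty$ and then $\varepsilon\to0$. The covariances converge by Lemma A.1. Corollary 2.8 therefore gives $H\ge c$ on $\Omega^\perp$.

The function $u_n(\theta Q)$ is a finite sum of products of cumulants. Each cumulant contains at least one smeared field from $\theta Q$. By Lemma A.2, $u_n(\theta Q)$ converges in $L^2(D^n)$, and its limit is $V_n^*\widehat Q$. Lemma 2.5 shows that $V_n:L^2(D^n)\to\mathcal H$ is bounded. Proposition 2.9 and density now give

$$
\langle\Psi,e^{-3H}\Psi\rangle\le\delta\|\Psi\|^2+C\sum_{n=1}^N\|V_n^*\Psi\|^2,\qquad\Psi\perp\Omega .
$$

With $\delta=e^{-3E}/2$, we obtain

$$
\|\Psi\|^2\lesssim\sum_{n=1}^N\|V_n^*\Psi\|^2,\qquad\Psi\in1_{(0,E]}(H)\mathcal H. \tag{2.10}
$$

It remains to reduce to finitely many test functions. Divide $D$ into cells $(0,3)\times(\mathbf a+[0,1)^2)$. Let $\Pi$ act in each cell by the same finite rank projection. We claim that

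$$
\|(1-\Pi^{\otimes n})V_n^*\|\to0\quad\text{as }\Pi\uparrow1 . \tag{2.11}
$$

The kernel of $V_n^*V_n$ is a sum over partitions of the points $\theta z_1,\dots,\theta z_n,z_1',\dots,z_n'$ in which every block meets both groups. Each term is a product of cumulants. It is thus a tensor product of operators $L^2(D^j)\to L^2(D^i)$ with $i,j\ge1$.

Cut one such operator into matrix blocks indexed by cells. By Lemma A.2, their Hilbert–Schmidt norms are summable modulo simultaneous translation. Since $i,j\ge1$, this sum bounds every row and column sum, and hence the operator norm. After multiplication by $1-\Pi^{\otimes i}$, the sum tends to zero by dominated convergence. This proves (2.11).

We may therefore replace $V_n^*$ by $\Pi^{\otimes n}V_n^*$ in (2.10). The result is (2.1) for a finite family of $L^2$ functions $g$, each supported in a product of cells. Replacing $g$ by $g'$, supported in the same product, changes the sequence $\langle V_ng_{\mathbf a},\Psi\rangle$ by at most $\|g-g'\|\,\|V_n^*\Psi\|$ in $\ell^2$. Permutations of ordered products span a dense set, and $V_n$ is invariant under permutations. Approximating and absorbing the error proves (2.1). ∎

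## 3 Particles and scattering

Section 2 has given a mass gap and the estimate (2.1). We now combine them with locality.

Write $\mathcal H=\mathcal H_+\oplus\mathcal H_-$ for the even and odd sectors. By (W3), $\Omega^\perp=L^2(\mathbb R^2;\mathfrak h_+\oplus\mathfrak h_-)$. The momentum $P$ acts by multiplication, and $M$ acts on $\mathfrak h_\pm$. Let $\mathcal H_1$ be the closed span of the eigenvectors of $M$ in $\Omega^\perp$. Let $\mathcal H_2^{\rm out/in}$ be the spaces of Haag–Ruelle pairs of odd particles with masses below $3m$, defined in (W4).

In Subsection 3.2 we prove the following.

**Theorem 3.1.** *For every $E<3m$, the space $1_{[0,E]}(M)\mathfrak h_-$ has finite dimension. Thus the odd spectrum below $3m$ consists of mass shells $m=m_1<m_2<\cdots$ of finite multiplicity, which can accumulate only at $3m$. The shell of mass $m$ is isolated in the full spectrum, and the Källén–Lehmann measure of $\phi$ has an atom there.*

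The main result is proved in Subsection 3.3.

**Theorem 3.2.** *For every $\lambda>0$ and $\sigma>\sigma_c(\lambda)$,*

$$
1_{[0,4m)}(M)\mathcal H_+=\mathbb C\Omega\oplus1_{[0,4m)}(M)\big((\mathcal H_1\cap\mathcal H_+)\oplus\mathcal H_2^{\rm out}\big),
$$

*and the same holds with $\mathcal H_2^{\rm in}$. Consequently (1.2) holds, and the two-particle S-matrix of the odd particles is unitary at all center of mass energies below $4m$.*

We will use the classical bound [Fe, Sp]

$$
M\ge2m\quad\text{on }\mathcal H_+\ominus\mathbb C\Omega . \tag{3.1}
$$

To see it, apply (C3) to $\operatorname{Cov}(\theta Q,Q_t)$ for an even monomial $Q$. Every pairing that occurs has at least two links between the two factors, so the covariance is $O(e^{-2mt})$.

### 3.1 Truncated products in real time

Let $\mathcal P$ be the algebra of Wightman polynomials with Schwartz test functions. Continuity in $A\in\mathcal P$ refers to its test functions, at bounded degree. Write $A(\mathbf x)$ for the spatial translate of $A$.

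Given a smooth multiplier $b$ of total energy and momentum, define $A^b$ by multiplying the Fourier transforms of the test functions by $b$. Then $A^b\Omega=b(H,P)A\Omega$, and the energy-momentum transfer of $A^b$ lies in $\operatorname{supp}b$.

Define vectors $W(A_1,\dots,A_n)$ recursively by $W(\emptyset)=\Omega$ and

$$
A_1\cdots A_n\Omega=\sum_{J\subset\{1,\dots,n\}}\Big\langle\Omega,\prod_{j\notin J}A_j\,\Omega\Big\rangle\,W\big((A_j)_{j\in J}\big), \tag{3.2}
$$

keeping the order of the operators. Induction on $n$ gives three rules.

1. $W(\dots,A,B,\dots)-W(\dots,B,A,\dots)=W(\dots,[A,B],\dots)$.
2. $W(A_1,\dots,A_n)=0$ if some $A_j$ is a scalar, or if $A_n\Omega=0$.
3. $W(A_1,\dots,A_n)=A_1\cdots A_n\Omega$ if $A_j^*\Omega=0$ for every $j$.

The *seminorms of order $n$* are

$$
|\Psi|_{A_1,\dots,A_n}=\big\|\langle W(A_1(\mathbf x_1),\dots,A_n(\mathbf x_n)),\Psi\rangle\big\|_{L^2(\mathbb R^{2n})}.
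$$

By (3.2), the inner product of two vectors $W$ is a sum of products of truncated vacuum expectations, each involving operators from both vectors. The cluster property (W2) and Schur's test therefore give

$$
|\Psi|_{A_1,\dots,A_n}\le\|\Psi\|\prod_jp(A_j) \tag{3.3}
$$

with a continuous seminorm $p$.

For $n=1$ and $\Psi\perp\Omega$, Plancherel's theorem gives

$$
|\Psi|_A^2=(2\pi)^2\int|\langle v_A(\mathbf p),\Psi(\mathbf p)\rangle|^2d\mathbf p,\qquad v_A=W(A), \tag{3.4}
$$

and $\|v_A(\mathbf p)\|$ is essentially bounded by (3.3).

**Lemma 3.3.** *Let $(\Psi_k)$ be a bounded sequence in $1_{(0,E]}(H)\mathcal H$.*

(a) *If every seminorm of $\Psi_k$, of every order, tends to zero, then $\Psi_k\to0$.*

(b) *Suppose that all seminorms of order $n-1\ge1$ tend to zero. Then $|\Psi_k|_{A_1,\dots,A_n}\to0$ whenever $A_j\Omega\in\mathbb C\Omega$ for some $j$.*

*Proof.* (a) Let $g$ be an ordered product. Use the time differences $s_j=t_j-t_{j-1}$, with $t_0=0$. They are bounded below by a positive constant on $\operatorname{supp}g$. Choose a smooth $\zeta$ with bounded derivatives, equal to one near $[0,\infty)^n$ and supported in $(-1,\infty)^n$. The formula

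$$
\int\gamma(s,\mathbf x)\,e^{i\sum E_js_j}\,ds=\zeta(E_1,\dots,E_n)\int g(s,\mathbf x)\,e^{-\sum E_js_j}\,ds
$$

defines a Schwartz function $\gamma$.

Euclidean Wick products obey the same recursion as (3.2). Every term in the expansion of $W(\phi(x_1),\dots,\phi(x_n))$ has Fourier support in $\{E_j\ge0\}$. By (W1), its Laplace transform is the corresponding Euclidean term. Hence

$$
V_ng_{\mathbf a}=\int\gamma_{\mathbf a}(x)\,W(\phi(x_1),\dots,\phi(x_n))\,dx .
$$

Expand $\gamma$ in products of Hermite functions of $x_1,\dots,x_n$. The coefficients decrease rapidly. For each product, Sobolev's inequality bounds the $\ell^2$ norm in $\mathbf a$ by the $L^2$ norms of finitely many derivatives. These are seminorms of order $n$. By (3.3) and dominated convergence, the right side of (2.1) tends to zero along $\Psi_k$.

(b) By rule 2 we may assume $A_j\Omega=0$. Move $A_j$ to the last position, where it gives zero. By rule 1, each exchange produces a term with squared norm

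$$
\int|\Psi_k|^2_{\dots,[A_j,A_i(\mathbf r)],\dots}\,d\mathbf r .
$$

The integrand has order $n-1$, so it tends to zero for each $\mathbf r$. By (W2) and (3.3), it is $O(\langle\mathbf r\rangle^{-\infty})$ uniformly in $k$. ∎

### 3.2 The odd sector

**Proposition 3.4.** *Let $E<3m$ and let $(\Psi_k)$ be bounded in $1_{(0,E]}(H)\mathcal H_-$. If $|\Psi_k|_A\to0$ for every $A\in\mathcal P$, then $\Psi_k\to0$.*

*Proof.* Choose $\mu\in(0,m)$ with $E<3\mu$. We show by induction that all seminorms of order $n\ge2$ tend to zero. We may assume that each $A_j$ has a definite parity.

If $A_j$ is odd, take a smooth function $b$ of the energy that vanishes below $\mu$ and equals one on $[m,\infty)$. If $A_j$ is even, use $2\mu$ and $2m$ instead. By the mass gap and (3.1), $(A_j-A_j^b)\Omega\in\mathbb C\Omega$. Lemma 3.3(b) allows us to replace $A_j$ by $A_j^b$.

Now $A_j^*\Omega=0$, so rule 3 applies. An odd product of at least two such operators raises the energy by at least $3\mu$. The resulting vector is orthogonal to $\Psi_k$, and so is the vector given by an even product. Lemma 3.3(a) concludes the proof. ∎

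*Proof of Theorem 3.1.* Suppose that $(v_k)$ is an infinite orthonormal sequence in $1_{[0,E]}(M)\mathfrak h_-$. Put $\Psi_k(\mathbf p)=f(\mathbf p)v_k$, with $\|f\|_2=1$. Choose the support of $f$ so close to zero that the energies are bounded by some $E'<3m$. By (3.4) and dominated convergence, $|\Psi_k|_A\to0$ for every $A$. This contradicts Proposition 3.4.

By (3.1), the mass $m$ belongs to the odd spectrum and is isolated in the full spectrum. If the two-point function decayed at a rate greater than $m$, then (C3) would give the same rate for all odd monomials. This is impossible. So $m$ is an isolated point of the support of the Källén–Lehmann measure, and hence an atom. ∎

### 3.3 The even sector

Call $B\in\mathcal P$ a *creator* if it is odd, its energy-momentum transfer is a compact set of positive energy, and $MB\Omega=m_iB\Omega$ for one of the masses in Theorem 3.1.

**Proposition 3.5.** *Let $E<4m$ and let $(\Psi_k)$ be bounded in $1_{(0,E]}(H)\mathcal H_+$. Suppose that $|\Psi_k|_A\to0$ for all $A\in\mathcal P$, and that $|\Psi_k|_{B_1,B_2}\to0$ for all creators $B_1,B_2$. Then $\Psi_k\to0$.*

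*Proof.* Choose $\mu\in(0,m)$ with $E<4\mu$, and argue by induction as in Proposition 3.4. After the replacements, an even product of at least two operators raises the energy by at least $4\mu$, unless it consists of exactly two odd operators.

In that case, the part of either operator with energy transfer above $E-\mu$ contributes nothing. We may thus assume that both transfers are at most $3\mu<3m$. By Theorem 3.1, each $A_j\Omega$ lies on finitely many shells. Smooth compactly supported multipliers separate these shells, so $A_j\Omega$ is a finite sum of vectors $B\Omega$ with $B$ a creator. Lemma 3.3(b) and the hypothesis settle order two. The induction and Lemma 3.3(a) then apply. ∎

*Proof of Theorem 3.2.* Let $\mathcal K$ consist of the vectors in $1_{[0,4m)}(M)\mathcal H_+$ orthogonal to $\Omega$, $\mathcal H_1$ and $\mathcal H_2^{\rm out}$. It is Poincaré invariant, and $M$ has no eigenvalues on it.

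Suppose $\mathcal K\ne0$. The thresholds $m_i+m_j$ do not accumulate below $4m$. Hence $\mathcal K$ contains a unit vector $\Psi$ whose energy-momentum support is compact, lies in $\{H<4m\}$ and avoids all threshold masses. Put $\Psi_t=e^{-itH}\Psi$. We write $X_t\approx0$ if

$$
\frac1T\int_0^T\|X_t\|^2dt\to0\qquad(T\to\infty).
$$

**Step 1: one operator.** For almost every $\mathbf p$, the vector $\Psi(\mathbf p)$ lies in the continuous subspace of $\sqrt{M^2+\mathbf p^2}$. Wiener's theorem, (3.4) and dominated convergence give

$$
|\Psi_t|_A\approx0,\qquad A\in\mathcal P. \tag{3.5}
$$

**Step 2: the two-body equation.** Fix creators $B_1,B_2$ with masses $\mu_1,\mu_2$. Set $\omega_j(\mathbf p)=\sqrt{\mu_j^2+\mathbf p^2}$ and

$$
\psi_t(\mathbf x,\mathbf y)=\langle B_1(\mathbf x)B_2(\mathbf y)\Omega,\Psi_t\rangle .
$$

Then $\|\psi_t\|_2=|\Psi_t|_{B_1,B_2}$ is bounded, and the Fourier transform of $\psi_t$ has fixed compact support. Let $\omega$ be the Fourier multiplier $\omega_1(\mathbf p_1)+\omega_2(\mathbf p_2)$.

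Let $N_j=B_j^{b}$ with $b(E,\mathbf p)=E-\omega_j(\mathbf p)$. Then $N_j\Omega=0$. Commuting $H$ through the two creators gives

$$
i\partial_t\psi_t=\omega\psi_t+\eta_t,\qquad
\eta_t(\mathbf x,\mathbf y)=\langle[N_1(\mathbf x),B_2(\mathbf y)]\Omega,\Psi_t\rangle . \tag{3.6}
$$

With $\mathbf r=\mathbf x-\mathbf y$,

$$
\|\langle\mathbf r\rangle^2\eta_t\|_2^2=\int\langle\mathbf r\rangle^4\,|\Psi_t|^2_{[N_1(\mathbf r),B_2]}\,d\mathbf r .
$$

By (W2), (3.3) and (3.5), this quantity is bounded in $t$, and

$$
\langle\mathbf r\rangle^2\eta_t\approx0 . \tag{3.7}
$$

Let $f_1,f_2$ be wave packets with disjoint velocity supports. In the notation of (W4),

$$
\langle f_1\otimes f_2,e^{it\omega}\psi_t\rangle=\langle B_{1,t}(f_1)B_{2,t}(f_2)\Omega,\Psi\rangle\to0\qquad(t\to+\infty),
$$

because $\Psi\perp\mathcal H_2^{\rm out}$. Such products span a dense subspace of $L^2(\mathbb R^4)$. Hence

$$
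e^{it\omega}\psi_t\rightharpoonup0\qquad(t\to+\infty). \tag{3.8}
$$

**Step 3: removal of the threshold.** Choose $b\in C_c^\infty(\mathbb R^3)$ equal to one on the spectral support of $\Psi$ and zero near the shell of mass $\mu_1+\mu_2$. Write $\Psi_t=b(H,P)\Psi_t$ as an integral of space-time translates of $\Psi_t$ against a Schwartz function. By (3.6),

$$
\|\psi_{t+s}-e^{-is\omega}\psi_t\|\le\Big|\int_t^{t+s}\|\eta_u\|\,du\Big| .
$$

Together with (3.7), this gives $\psi_t-b(\omega,\mathbf p_1+\mathbf p_2)\psi_t\approx0$.

The relative velocity $v=\nabla\omega_1(\mathbf p_1)-\nabla\omega_2(\mathbf p_2)$ vanishes only at total mass $\mu_1+\mu_2$. Thus $b(\omega,\mathbf p_1+\mathbf p_2)$ is a finite sum of multipliers $\zeta\in C_c^\infty(\mathbb R^4)$, each supported where $e\cdot v\ge c>0$ for some unit vector $e$. To prove $\psi_t\approx0$, it suffices to show $\zeta\psi_t\approx0$ for each of them.

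**Step 4: incoming and outgoing parts.** Let $1_\pm$ be the indicator of $\{\pm e\cdot\mathbf r\ge0\}$. Then

$$
\|1_\pm\,\zeta\,e^{\pm iu\omega}\langle\mathbf r\rangle^{-2}\|\lesssim\langle u\rangle^{-2},\qquad u\ge0 . \tag{3.9}
$$

Indeed, on $|\mathbf r|\ge cu/2$ the weight gives this bound. The remaining part involves the convolution kernel of $\zeta e^{\pm iu\omega}$ only where $\pm e\cdot\mathbf r\ge-cu/2$. There the gradient of the phase has size at least $c'(u+|\mathbf x|+|\mathbf y|)$, so the kernel has $L^1$ norm $O(u^{-\infty})$.

Apply Duhamel's formula to (3.6), first from $+\infty$ using (3.8), and then from time zero:

$$
\begin{aligned}
1_+\zeta\psi_t&=i\int_0^\infty1_+\zeta e^{iu\omega}\eta_{t+u}\,du,\\
1_-\zeta\psi_t&=1_-\zeta e^{-it\omega}\psi_0-i\int_0^t1_-\zeta e^{-iu\omega}\eta_{t-u}\,du .
\end{aligned}
$$

Both integrals are $\approx0$ by (3.7) and (3.9). The term containing $\psi_0$ tends to zero by (3.9) and density. We conclude that

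$$
|\Psi_t|_{B_1,B_2}\approx0 . \tag{3.10}
$$

**Step 5: conclusion.** Choose countable dense families of test functions for the operators $A$ and for the pairs of creators. By (3.5) and (3.10), there are times $t_k$ at which the first $k$ corresponding seminorms are at most $1/k$. By (3.3), the sequence $\Psi_{t_k}$ satisfies the hypotheses of Proposition 3.5. It therefore tends to zero, although $\|\Psi_{t_k}\|=1$. Hence $\mathcal K=0$.

The incoming statement follows by reversing the direction of time. Thus the two isometric wave operators have the same range below $4m$, which gives unitarity. Combining this with Theorem 3.1 gives (1.2). ∎

## A Appendix

### A.1 Correlation inequalities

The following facts concern ferromagnetic lattice φ⁴ measures. In (C1)–(C3) the quadratic coefficient may depend on the site. Such measures are limits of block spin Ising models [SG].

**(C1)** (Griffiths; see [GJ, Ch. 4].) At zero external field, moments are nonnegative. They decrease when a quadratic or quartic coefficient increases, and when some fields are set to zero.

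**(C2)** For any real external field, $\operatorname{Cov}(\phi_x,\phi_y)$ is nonnegative and at most its value at zero field ([DSS], [BD, §2]). If $|\partial F/\partial\phi_z|\le a(z)$ and $|\partial F'/\partial\phi_z|\le a'(z)$, the FKG inequality gives
$$|\operatorname{Cov}(F,F')|\le\sum_{z,z'}a(z)\,a'(z')\operatorname{Cov}(\phi_z,\phi_{z'}).$$

**(C3)** (Gaussian and Lebowitz inequalities; [Ne], [GJ, §4.3].) At zero field, a moment is bounded by the sum over pairings of products of two-point functions. The covariance of two monomials is nonnegative. Up to a constant depending on their degrees, it is bounded by the sum over those pairings that link the two monomials.

**(C4)** On even tori, the measures are reflection positive and satisfy Gaussian domination [FSS],

$$
\mathbb E\,e^{\langle\nabla^\varepsilon\phi,h\rangle}\le e^{\|h\|^2/2}. \tag{A.1}
$$

The two-point function decreases in each coordinate up to half the period [MMS].

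**(C5)** ([BD, §4], based on [BFS].) For all $\lambda,\sigma$ there are $s_0$ and $r\in L^1(s_0,\infty)$ with the following property. For $s\ge s_0$, the periodic two-point function at $\sigma+s$ differs from the periodic $C_s$ by at most $r(s)$ in $L^1$, uniformly in the spacing and the period.

Evaluating the counterterm on a torus instead of the full lattice shifts $\sigma$ by an amount that tends to zero as the period grows, uniformly in $\varepsilon$. Since $\sigma>\sigma_c$, this is harmless by (C1). Comparison of boxes with large tori now gives (2.3), with $r=\chi$ on $(0,s_0)$.

### A.2 The infinite volume and continuum limits

**Lemma A.1.** *Fix a smeared moment with compactly supported test functions. Its values in $\Lambda_R$, on the torus $\mathbb T_{2R}$ of side $2R$, and on the infinite lattice differ by $o(1)$ as $R=2^j\to\infty$, uniformly in $\varepsilon$. In particular, the infinite lattice moments converge to the Schwinger functions of Theorem 2.2.*

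*Proof.* Let $f\ge0$ have compact support. Let $G^{(i)}$ be the two-point function on $\mathbb T_{2R}$ with the field set to zero on the planes $x_l=\pm R/2$ for $l<i$. Let $\theta_i$ be the reflection in the planes $x_i=\pm R/2$.

Given the field on these planes, $\phi(f)$ and $\phi(\theta_if)$ are independent and identically distributed. The variance of their conditional mean is therefore $G^{(i)}(f,\theta_if)$. By (C2), their conditional variance is at most $G^{(i+1)}(f,f)$. Hence

$$
G^{(i)}(f,f)-G^{(i+1)}(f,f)\le G_{\mathbb T_{2R}}(f,\theta_if)\lesssim\chi/R,
$$

where the last step uses the monotonicity in (C4). Summing over $i=0,1,2$ gives $(G_{\mathbb T_{2R}}-G_{\Lambda_R})(f,f)\lesssim1/R$. Since $G_{\Lambda_R}\le G_{\Lambda_{2R}}\le G_{\mathbb T_{2R}}$, dyadic summation also gives $(G-G_{\Lambda_R})(f,f)\lesssim1/R$.

Next, suppose that a zero field ferromagnet with expectation $\mathbb E'$ is obtained from one with expectation $\mathbb E$ by deleting couplings. For real $f$,

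$$
|\mathbb Ee^{i\phi(f)}-\mathbb E'e^{i\phi(f)}|\le\tfrac12\big(\mathbb E\,\phi(|f|)^2-\mathbb E'\phi(|f|)^2\big).
$$

For Ising spins, use the monotone coupling of the two random cluster measures. The characteristic function is the mean of $\prod_C\cos f(C)$, and the second moment is the mean of $\sum_C|f|(C)^2$. Merging two clusters changes the product by at most $|f|(C)\,|f|(C')$ and increases the sum by twice that amount. The inequality passes to φ⁴ by [SG].

The characteristic functions are therefore close. By (C3) all moments are uniformly bounded, so they are close as well. ∎

By Lemma A.1, (C4) passes to the infinite lattice. In particular $\widehat G(p)\le\min\{\chi,C|p|^{-2}\}$. This bound and its position space form [So] give

$$
\mathsf g(0)\lesssim1,\qquad G(x)\lesssim(\varepsilon+|x|)^{-1}. \tag{A.2}
$$

Moreover $G(x)\le G(y)$ whenever $|y|_1\le|x|_\infty$ [MMS]. Averaging over $y$ in a slice yields

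$$
G(x)\lesssim\mathsf g(t),\qquad |x|_\infty\ge1,\quad t\in\varepsilon\mathbb Z\cap[0,|x|_\infty/2]. \tag{A.3}
$$

**Lemma A.2.** *In every box or cylinder, and on the infinite lattice, the cumulants satisfy*

$$
|S_n^T(z_1,\dots,z_n)|\le Ce^{-c\operatorname{diam}(z)}\sum_{\rm pairings}\prod_{\{i,j\}}\big(1+|z_i-z_j|^{-1}\big),
$$

*where $C,c>0$ depend on $n$ and lattice functions are extended as step functions. The infinite lattice cumulants converge in $L^2_{\rm loc}$ as $\varepsilon\to0$.*

*Proof.* Split the points into two groups at distance at least $\operatorname{diam}(z)/n$. A cumulant vanishes when the groups are independent. It is therefore a linear combination of products of moments, each product containing a covariance between the two groups. Now (C3) and (2.9) give the bound, whose right side is locally square integrable.

It remains to prove compactness of the moments $S_n$ in $L^2_{\rm loc}$ on the set where all times are distinct. Lemma A.1 then identifies the limit.

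Let $z_1$ vary in a small cube, inside a time slab that stays away from the other points. Let $Q_-$ and $Q_+$ be the products of the fields before and after the slab. By (C3) and (A.2), their Osterwalder–Schrader norms relative to the faces of the slab are locally uniformly bounded.

For $h$ supported in the cube put $X=\langle\nabla^\varepsilon\phi,h\rangle$. Consider the operator that transfers across the slab with the insertion $e^{wX}$, $w\in\mathbb C$. Its $2k$-fold reflection inserts $2k$ disjointly supported copies of $X$. Thus (A.1) and the multiple reflection bound [GJ, §10.5] bound its norm by $e^{C|w|^2\|h\|^2}$. Cauchy's estimate in $w$ gives

$$
|\mathbb E[Q_-XQ_+]|\lesssim\|h\| .
$$

So the discrete gradient of $S_n$ in $z_1$ is locally bounded in $L^2$. The same holds for each variable, and Rellich's theorem applies. ∎

### A.3 Some facts on Wightman fields

We use the following for a Wightman theory with a unique vacuum and a mass gap.

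**(W1)** ([OS].) For $0<t_1<\dots<t_n$, the vector associated with the Euclidean product $\phi(x_1)\cdots\phi(x_n)$ is the continuation of $\phi(x_1)\cdots\phi(x_n)\Omega$ to imaginary times. It is the Laplace transform in the nonnegative energies conjugate to $t_j-t_{j-1}$. These vectors, together with $\Omega$, span a dense subspace.

**(W2)** ([Ru], [Jo].) For $A,B\in\mathcal P$, locality allows $[A,B(\mathbf r)]$ to be represented by test functions whose Schwartz seminorms are $O(\langle\mathbf r\rangle^{-\infty})$. Truncated vacuum expectations of $A_1(\mathbf x_1),\dots,A_n(\mathbf x_n)$ decrease rapidly in the differences of the $\mathbf x_j$. The bounds are continuous in the test functions.

**(W3)** (Wigner–Mackey decomposition.) On $\Omega^\perp$, the representation of the Poincaré group is a direct integral of massive representations. Thus $\Omega^\perp=L^2(\mathbb R^2;\mathfrak h)$, with $P=\mathbf p$ and $H=\sqrt{M^2+\mathbf p^2}$, where $M$ acts on $\mathfrak h$. The same holds for every closed invariant subspace of $\Omega^\perp$.

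**(W4)** (Haag–Ruelle theory; [Ru], [He].) Let $B$ be a creator with dispersion relation $\omega_B$, and let $\hat f\in C_c^\infty(\mathbb R^2)$. Put

$$
B_t(f)=\int(e^{-it\omega_B}f)(\mathbf x)\,e^{itH}B(\mathbf x)e^{-itH}\,d\mathbf x .
$$

If the velocity supports $\nabla\omega_{B_j}(\operatorname{supp}\hat f_j)$ are disjoint, then $B_{1,t}(f_1)B_{2,t}(f_2)\Omega$ converges as $t\to\pm\infty$. The limits define Poincaré covariant isometries on the symmetric tensor square of the corresponding one-particle space. Their ranges are $\mathcal H_2^{\rm out}$ and $\mathcal H_2^{\rm in}$.
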